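\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title{Linear Representations of $Aut(F_n)$:\\ The Formanek--Zelmanov--Lubotzky Conjecture in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{twosides}{Theorem \ref{two sides}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{com}[thm]{Remark}

\def\f{F_n}
\def\A{{\cal A}}
\def\V{{\cal V}}
\def\C{{\mathbb C}}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction and Outline}\label{intro}

The free group $\f$ of rank $n\ge 2$ sits inside $Aut(\f)$ as the
normal subgroup of inner automorphisms, and one may ask how much of it
survives in a linear representation of the larger group. When $n=2$
all of it can survive, because $Aut(F_2)$ is linear \cite{dfg},
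\cite{kr}. When $n\ge 3$, Formanek and Procesi \cite{fp} showed that
every proper free factor of $\f$ has virtually solvable image. The
conjecture of Formanek, Zelmanov and Lubotzky (see \cite[Conjecture
6.12]{lu} and \cite[Conjecture 1.1]{ha}) predicts the same for $\f$
itself. In characteristic zero it was recently proved by Hanany.

\begin{thm}[{\cite[Theorem 1.2]{ha}}]\label{hanany}
If $n\ge 3$ and $R:Aut(\f)\to GL_m(\C)$ is a representation, then
$R(\f)$ is virtually unipotent.
\end{thm}

One reason for interest in the conjecture is its connection with finite
simple groups. Wiegold's conjecture asserts that, for $n\ge 3$ and a
finite simple group $S$, the group $Aut(\f)$ is transitive on the
normal subgroups $N$ of $\f$ with $\f/N\cong S$. Lubotzky \cite{lu}
singled out the weaker assertion that no such $N$ is characteristic,
the ``baby Wiegold conjecture''. For a fixed simple algebraic group
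$\mathbb G$, Theorem \ref{hanany} gives this weaker assertion for the
simple groups associated to ${\mathbb G}({\mathbb F}_p)$ with $p$ a
large prime \cite[Corollary 1.11]{ha}. It says nothing about a family
such as $PSL_3(2^k)$, $k\to\infty$, for which one needs representations
over infinite fields of characteristic $2$.

Our main theorem settles the conjecture of Formanek, Zelmanov and
Lubotzky in every positive characteristic, with a stronger conclusion.

\begin{thm}{\rm\bf (Finiteness Theorem).}\label{main}
Let $n\ge 3$, let $\Gamma$ be a subgroup of finite index in $Aut(\f)$,
and let $K$ be a field of characteristic $p>0$. For every
representation $R:\Gamma\to GL_m(K)$ the group $R(\Gamma\cap\f)$ is
finite.
\end{thm}

\begin{com}
The theorem fails for $n=2$. The quotient of the braid group $B_4$ by
its center has index two in $Aut(F_2)$, and $\sigma_1\sigma_3^{-1}$
corresponds to an inner automorphism \cite{dfg}. In the Burau
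representation this braid has eigenvalues $-t,1,-t^{-1}$, so it has
infinite order in $PGL_3({\mathbb F}_p(t))$. In characteristic zero
``virtually unipotent'' cannot be improved to ``finite'', as one sees
from the action of $Aut(\f)$ on the group algebra of $\f$ modulo the
cube of the augmentation ideal.
\end{com}

The group $Aut(F_3)$ has representations with infinite image in every
characteristic, since a subgroup of finite index maps onto a nonabelian
free group \cite{gl}. We do not know what happens in higher rank.

\vskip .2cm
\noindent{\bf Question:} If $n\ge 4$, does every linear representation
of $Aut(\f)$ in positive characteristic have finite image?
\vskip .2cm

Together, Theorems \ref{hanany} and \ref{main} prove the conjecture
over every field, and in fact over every commutative ring.

\begin{cor}\label{rings}
Let $n\ge 3$, let $\Gamma$ have finite index in $Aut(\f)$, and let $k$
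be a commutative ring. For every representation $R:\Gamma\to GL_m(k)$
the group $R(\Gamma\cap\f)$ is virtually nilpotent.
\end{cor}

\begin{proof}
After inducing we may assume that $\Gamma=Aut(\f)$. This group is
finitely generated, so we may assume that $k$ is a finitely generated
ring. Then $k$ has finitely many minimal primes, and its nilradical
$\mathfrak n$ satisfies ${\mathfrak n}^e=0$ for some $e$. The residue
field at a minimal prime either has positive characteristic or embeds
in $\C$. By Theorems \ref{hanany} and \ref{main} there is a subgroup
$H$ of finite index in $\f$ whose image over each of these fields is
unipotent. By Kolchin's theorem on unipotent linear groups, a product
of $m$ matrices of the form $R(u)-1$ with $u\in H$ has entries in
$\mathfrak n$. So a product of $me$ such matrices is zero, and $R(H)$
is nilpotent.
\end{proof}

We can now treat groups of Lie type of bounded rank over all finite
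fields at once. Twisted groups are included, and the rank is that of
the ambient algebraic group.

\begin{cor}\label{simple}
Fix integers $n$, $r$ and $d$.
\begin{enumerate}
\item If $n\ge 3$, then only finitely many finite simple groups of Lie
type of rank at most $r$ have the form $\f/N$ with $N$ characteristic.
\item If $n\ge 4$, then only finitely many of them have the form
$\f/N$ where the $Aut(\f)$-orbit of $N$ has at most $d$ elements.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose that $S_i=\f/N_i$ is a sequence of such groups with
$|S_i|\to\infty$. Since $Aut(\f)$ has finitely many subgroups of each
finite index, we may assume that all $N_i$ have the same stabilizer
$\Gamma$. Let $\Lambda$ be the third derived subgroup of $\Gamma$. It
has finite index in $Aut(\f)$. In case (1) this is because the index
two subgroup $SAut(\f)$ is perfect. In case (2) it is because
$Aut(\f)$ has property (T) \cite{kno}, \cite{kkn}, \cite{ni}, so that
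subgroups of finite index have finite abelianization.

The group $Out(S_i)$ is solvable of derived length at most three
\cite[Section 2.5]{gls}. Hence $\Lambda$ acts on $S_i$ by inner
automorphisms. This gives a homomorphism $R_i:\Lambda\to S_i$, which
agrees with the quotient map on $H=\Lambda\cap\f$. Since $H$ is normal
and of finite index in $\f$, we have $R_i(H)=S_i$ for large $i$.

The adjoint representation embeds $S_i$ in $GL_m(k_i)$ for a field
$k_i$ and an integer $m$ that depends only on $r$. Let $K$ be a
nonprincipal ultraproduct of the $k_i$ and let $R:\Lambda\to GL_m(K)$
be the ultraproduct of the $R_i$. By Corollary \ref{rings} the
finitely generated group $R(H)$ has a nilpotent normal subgroup of some
finite index $c$. In particular $R(H)$ is finitely presented, so the
kernel of $R|_H$ is normally generated by a finite set. This set is
killed by $R_i$ for infinitely many $i$. For large such $i$ the group
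$S_i$ is a quotient of $R(H)$, and therefore $|S_i|\le c$. This is a
contradiction.
\end{proof}

For $n=2$ statement (1) is false, by the work of Chen, Lubotzky and
Tiep \cite{clt}. Our argument gives no information about alternating
groups or about families of unbounded rank.

Two further consequences are proved in Section \ref{applications}. The
first is a version of Theorem \ref{main} that involves only a
representation of $\f$. Over $\C$, representations with finite orbit
were studied by Landesman and Litt \cite{ll}, under the assumption that
the dimension is small compared to $n$.

\begin{cor}\label{orbits}
Let $n\ge 3$ and let $\rho:\f\to GL_m(K)$ be a representation in
positive characteristic. If the representations $\rho\circ\phi$,
$\phi\in Aut(\f)$, fall into finitely many isomorphism classes, then
$\rho$ has finite image.
\end{cor}

The second is a step towards the Question above.

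\begin{cor}\label{polynomial}
Let $n\ge 4$ and let $\cal H$ be a finitely generated subgroup of
$Out(\f)$ all of whose elements grow polynomially. Then $\cal H$ has
finite image in every linear representation of $Out(\f)$ in positive
characteristic.
\end{cor}

We now outline the proof of Theorem \ref{main}. There is a local step,
which concerns proper free factors, and a step that passes from local
to global.

In Section \ref{factors} we show that every element of a proper free
factor has eigenvalues that are roots of unity. The argument applies
the relation exploited by Formanek and Procesi \cite{fp} to a quadratic
form built from eigenvalues. This form plays the part of squared
translation length in the arguments of Gersten \cite{ge} and Bridson
\cite{br}; Button \cite{bu} has used arguments of this kind for linear
groups in positive characteristic. Our proof is valid over any field.
In characteristic zero the conclusion is due to Hanany (see
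\cite[Section 1]{ha}). In characteristic $p$ it implies that proper
free factors have finite image.

For the second step we follow the strategy of \cite{ha}, and the
surface described in Section \ref{family} is taken from that paper. The
group $\f$ is realized as the fundamental group of a fiber in an
algebraic family $X$ of punctured planes. When two punctures collide,
the fiber breaks into two pieces. Their fundamental groups $A$ and $A'$
are proper free factors of $\f$, and both are normalized by a loop
$\mu$ that encircles the degenerate fiber. In Section
\ref{contracting} we prove:

\begin{twosides}
Let $K$ have positive characteristic and let $R:\pi_1(X)\to GL_m(K)$
be a representation. If $R(A)$ and $R(A')$ are finite and $R(\mu)$ has
finite order, then $R(\f)$ is finite.
\end{twosides}

The reason is that a Shafarevich morphism contracts the degenerate
fiber, and so it contracts the general fiber as well. Hanany uses the
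Shafarevich morphism of Bakker, Brunebarbe and Tsimerman \cite{bbt},
after applying theorems of Mochizuki on harmonic bundles; both tools
require complex coefficients. We use the Shafarevich morphism that Deng
and Yamanoi \cite{dy} constructed for coefficients of characteristic
$p$. It remains to arrange that $\mu$ has finite order. In Section
\ref{main proof} we do this by letting $Aut(\f)$ act on the algebra
spanned by the image of $\f$, which avoids any discussion of Zariski
closures or semisimplicity.

Throughout, $x_1,\dots,x_n$ is a basis of $\f$, and $u\in\f$ is
identified with the automorphism $v\mapsto uvu^{-1}$. Thus $\phi
u\phi^{-1}=\phi(u)$ in $Aut(\f)$.

\section{Free factors}\label{factors}

\subsection{Finiteness criteria}

We will use the following classical facts; for (2) and (3) see
\cite[Chapter 4]{we}.

\begin{lem}\label{classical}
\begin{enumerate}
\item In positive characteristic, a matrix whose eigenvalues are roots
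of unity has finite order.
\item A finitely generated linear group all of whose elements have
finite order is finite.
\item A finitely generated linear group is residually finite.
\item If $G$ is generated by finitely many elements of finite order and
its center has finite index, then $G$ is finite.
\end{enumerate}
\end{lem}

For (1), a power of the matrix is unipotent, and a unipotent matrix has
order a power of the characteristic. For (4), the commutator subgroup
is finite by a theorem of Schur, and the abelianization is finite by
hypothesis.

\subsection{A pairing on commuting matrices}

Let $K$ be an algebraically closed field and let $\nu:K^\times\to
\mathbb R$ be any homomorphism.

\begin{defn}
Suppose that $g,h\in GL_m(K)$ commute. Put them simultaneously in
triangular form, with diagonal entries $\alpha_1,\dots,\alpha_m$ and
$\beta_1,\dots,\beta_m$, and set
$$\langle g,h\rangle=\sum_{i=1}^m\nu(\alpha_i)\nu(\beta_i).$$
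\end{defn}

\begin{lem}\label{pairing}
The number $\langle g,h\rangle$ is well defined, symmetric in $g$ and
$h$, and invariant under simultaneous conjugation. For fixed $h$, the
function $g\mapsto\langle g,h\rangle$ is a homomorphism on the
centralizer of $h$.
\end{lem}

\begin{proof}
Let $V_\beta$ be the generalized eigenspace of $h$ for the eigenvalue
$\beta$. Every $g$ in the centralizer of $h$ preserves $V_\beta$, and
the eigenvalues of $g$ on $V_\beta$ are the $\alpha_i$ with
$\beta_i=\beta$. Hence
$$\langle g,h\rangle=\sum_\beta\nu(\beta)\,\nu\big(\det(g|_{V_\beta})\big).$$
The right side does not depend on the triangular form and is additive
in $g$. Symmetry and invariance are clear from the definition.
\end{proof}

\subsection{Eigenvalues of elements of free factors}

\begin{prop}\label{roots}
Let $n\ge 3$ and let $R:Aut(\f)\to GL_m(K)$ be a representation over
any field. If $w$ belongs to a proper free factor of $\f$, then all
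eigenvalues of $R(w)$ are roots of unity.
\end{prop}

\begin{proof}
We may assume that $K$ is algebraically closed and, after conjugating
in $Aut(\f)$, that the free factor is contained in $P=\langle
x_1,\dots,x_{n-1}\rangle$. Fix a homomorphism $\nu:K^\times\to\mathbb
R$. For commuting $g,h\in Aut(\f)$ write $\langle g,h\rangle$ for
$\langle R(g),R(h)\rangle$.

For $w\in P$ let $\tau_w$ be the automorphism that fixes $P$ pointwise
and sends $x_n$ to $x_nw$. The map $w\mapsto\tau_w$ is a homomorphism,
and $\tau_w$ commutes with every $u\in P$. By Lemma \ref{pairing},
$$b(u,w)=\langle u,\tau_w\rangle$$
is a homomorphism $P\to\mathbb R$ in each variable.

The relation $\tau_wx_n\tau_w^{-1}=x_nw$ can be rewritten as
$x_n^{-1}\tau_wx_n=w\tau_w$. Thus $\tau_w$ is conjugate to $w\tau_w$,
and
$$\langle\tau_w,\tau_w\rangle=\langle w\tau_w,w\tau_w\rangle
=\langle w,w\rangle+2b(w,w)+\langle\tau_w,\tau_w\rangle .$$
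We conclude that
\begin{equation}\label{quadratic}
\langle w,w\rangle=-2b(w,w)\qquad\text{for all }w\in P.
\end{equation}

Let $i,j\le n-1$ be distinct; such pairs exist because $n\ge 3$. For
every integer $k$ the element $x_ix_j^k$ is conjugate to $x_i$ in
$Aut(\f)$. By (\ref{quadratic}),
$$b(x_i,x_i)+k\big(b(x_i,x_j)+b(x_j,x_i)\big)+k^2b(x_j,x_j)$$
is independent of $k$. So $b(x_j,x_j)=0$ and $b(x_i,x_j)=-b(x_j,x_i)$.
It follows that $b(w,w)=0$, and hence $\langle w,w\rangle=0$, for all
$w\in P$.

Now $\langle w,w\rangle$ is the sum of the numbers $\nu(\alpha)^2$ over
the eigenvalues $\alpha$ of $R(w)$. So each $\alpha$ is killed by every
homomorphism $\nu$. Since $\mathbb R$ is divisible, an element of
infinite order in $K^\times$ is sent to $1$ by some $\nu$. Hence each
$\alpha$ is a root of unity.
\end{proof}

\begin{cor}\label{finite factors}
If in addition $K$ has positive characteristic, then every proper free
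factor of $\f$ has finite image under $R$.
\end{cor}

\begin{proof}
Combine Proposition \ref{roots} with Lemma \ref{classical}(1) and (2).
\end{proof}

\section{A family of punctured planes}\label{family}

All varieties in this section and the next are complex, and fundamental
groups and local systems refer to the classical topology. The field $K$
enters only as the field of coefficients.

\subsection{The family and its monodromy}

Let $B=\C\setminus\{0,3,4,\dots,n\}$ and
$$X=\{(z,w)\in B\times B\mid z\ne w\}.$$
The projection $f:X\to B$, $f(z,w)=z$, is a fiber bundle whose fiber is
a plane with $n$ punctures. Take $(z_0,w_0)=(\frac1{10},\frac12)$ as
the base point and set $\pi=\pi_1(X)$. Since $\pi_2(B)=0$, there is an
exact sequence
$$1\to\f\to\pi\to\pi_1(B)\to 1.$$
Conjugation gives a homomorphism $c:\pi\to Aut(\f)$ that is the
identity on $\f$.

The circle $|w|=\frac12$ cuts the base fiber into two pieces. Choose
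the basis of $\f$ so that $x_1,x_2$ are loops in the inner piece around
$0$ and $z_0$, their product $\delta=x_1x_2$ is the circle, and
$x_3,\dots,x_n$ are loops in the outer piece around $3,\dots,n$. The
fundamental groups of the two pieces are
$$A=\langle x_1,x_2\rangle\qquad\text{and}\qquad
A'=\langle\delta,x_3,\dots,x_n\rangle .$$
For $n\ge 3$ both are proper free factors. A small loop around any
puncture, including $\infty$, is conjugate into $A$ or into $A'$.

Let $\mu\in\pi$ be the loop $\theta\mapsto(z_0e^{i\theta},w_0)$,
$0\le\theta\le2\pi$. It carries the puncture $z_0$ once around the
puncture $0$, so its monodromy is a Dehn twist in a circle that
encloses these two punctures. Thus, for a sign $\epsilon$ that depends
on conventions,
\begin{equation}\label{twist}
c(\mu)(x_i)=\delta^{\epsilon}x_i\delta^{-\epsilon}\quad(i=1,2),
\qquad c(\mu)(x_i)=x_i\quad(i\ge 3).
\end{equation}
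In particular $\mu$ normalizes both $A$ and $A'$.

\subsection{The degenerate fiber}

Let $B^+=B\cup\{0\}$ and let $X^+$ be the blow-up of
$B^+\times{\mathbb P}^1$ at $(0,0)$. It is a smooth quasi-projective
surface that contains $X$ as a Zariski open set, and $f$ extends to a
proper morphism $f^+:X^+\to B^+$. The fiber over $0$ is $E\cup L$,
where $E$ is the exceptional curve and $L$ is the strict transform of
$\{0\}\times{\mathbb P}^1$.

\begin{defn}
An open set $N\subset X^+$ is {\it one-sided} if $N\cap X$ is connected
and the image of its fundamental group in $\pi$ is conjugate into
$A\langle\mu\rangle$ or into $A'\langle\mu\rangle$.
\end{defn}

\begin{lem}\label{one sided}
Each of the curves $E$ and $L$ is contained in a one-sided open set,
and so is each point of $X^+\setminus X$.
\end{lem}

\begin{proof}
The functions $z$, $w$ and $z/w$ are morphisms from $X^+$ to ${\mathbb
P}^1$. The open sets
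$$N_E=\{|z|<\tfrac15,\ |w|<1\}\qquad\text{and}\qquad
N_L=\{|z|<\tfrac15,\ |z/w|<\tfrac12\}$$
contain $E$ and $L$ respectively. Their intersections with $X$ are
fiber bundles over the punctured disk $0<|z|<\frac15$, and $w=w_0$ is a
section of both. The fibers over $z_0$ are
$$\{|w|<1\}\setminus\{0,z_0\}\qquad\text{and}\qquad
\{|w|>\tfrac15\}\setminus\{3,\dots,n\},$$
which deformation retract to the inner and the outer piece. So the
images of the two fundamental groups in $\pi$ are $A\langle\mu\rangle$
and $A'\langle\mu\rangle$.

A point of $X^+\setminus X$ that is not on $E\cup L$ lies over $B$, on
exactly one of the sections $w=z$ and $w=0,3,\dots,n,\infty$. It has a
neighborhood that meets $X$ in the product of a disk and a punctured
disk. The fundamental group of this product is generated by a loop
around a puncture of a fiber, and such a loop is conjugate in $\pi$
into $A$ or $A'$.
\end{proof}

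\section{Contracting the fibers}\label{contracting}

\subsection{Shafarevich morphisms}

The following is part of the main theorem of Deng and Yamanoi.

\begin{thm}[{\cite[Theorem A]{dy}}]\label{shafarevich}
Let $Y$ be a normal complex quasi-projective variety, let $K$ be a
field of positive characteristic, and let $\varrho:\pi_1(Y)\to
GL_m(K)$ be a representation. There is a morphism $sh:Y\to Sh$ to a
quasi-projective variety with the following property. For every
connected Zariski closed subset $Z\subset Y$, the set $sh(Z)$ is a
point if and only if the image of $\pi_1(Z)$ under $\varrho$ is
finite.\qed
\end{thm}

\subsection{From the two sides to the whole fiber}

\begin{thm}\label{two sides}
Let $K$ have positive characteristic and let $R:\pi_1(X)\to GL_m(K)$
be a representation. If $R(A)$ and $R(A')$ are finite and $R(\mu)$ has
finite order, then $R(\f)$ is finite.
\end{thm}

\begin{proof}
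We first pass to a finite cover on which the local system extends
across the boundary. Since $\mu$ normalizes $A$ and $A'$, the groups
$R(A\langle\mu\rangle)$ and $R(A'\langle\mu\rangle)$ are finite. By
Lemma \ref{classical}(3) there is a normal subgroup of finite index in
$R(\pi)$ that meets both of them trivially. Let $\pi_0$ be its preimage
in $\pi$. Then
\begin{itemize}
\item[$(*)$] every element of $\pi_0$ that is conjugate in $\pi$ into
$A\langle\mu\rangle$ or $A'\langle\mu\rangle$ lies in the kernel of
$R$.
\end{itemize}

Let $Y\to X$ be the finite cover corresponding to $\pi_0$. It is
algebraic by the Riemann existence theorem. Let $Y^+$ be the
normalization of $X^+$ in the function field of $Y$. Then $Y^+$ is a
normal quasi-projective surface, the map $q:Y^+\to X^+$ is finite, and
$Y=q^{-1}(X)$. Let $j:Y\to Y^+$ be the inclusion and let $\V$ be the
local system on $Y$ defined by $R|_{\pi_0}$.

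Suppose that $N\subset X^+$ is one-sided. By $(*)$, the local system
$\V$ is constant on each component of $q^{-1}(N\cap X)$. Since $Y^+$ is
normal, every nonempty connected open set $W\subset Y^+$ meets $Y$ in a
nonempty connected set. Applying this to the connected open subsets of
$q^{-1}(N)$, we see that the sheaf $\V^+=j_*\V$ is constant, with stalk
$K^m$, on each component of $q^{-1}(N)$. Lemma \ref{one sided} now has
two consequences. First, $\V^+$ is a local system on $Y^+$ that extends
$\V$. Second, $\V^+$ has trivial monodromy on each irreducible
component of $q^{-1}(E\cup L)$, because such a component is connected
and is mapped by $q$ into $E$ or into $L$.

Let $sh:Y^+\to Sh$ be the morphism given by Theorem \ref{shafarevich}
for the monodromy of $\V^+$, and let $g=f^+q:Y^+\to B^+$. The morphism
$g$ is proper. Each irreducible component of $g^{-1}(0)=q^{-1}(E\cup
L)$ is contracted by $sh$, so $sh(g^{-1}(0))$ is a finite set. Since
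$Sh$ is quasi-projective, this set is contained in an affine open
subset $O$. By properness,
$$g\big(sh^{-1}(Sh\setminus O)\big)$$
is Zariski closed in $B^+$. It does not contain $0$, so it is finite.
Choose $z\in B$ outside it. Each connected component $Z$ of $g^{-1}(z)$
is complete and is mapped by $sh$ into the affine variety $O$. Hence
$sh(Z)$ is a point. By the other implication in Theorem
\ref{shafarevich}, the monodromy of $\V^+$ on $Z$ is finite.

Finally, let $Z_0$ be a component of $q^{-1}(f^{-1}(z))$. It is
contained in one of the sets $Z$, so $\V$ has finite monodromy on
$Z_0$. Since $\f$ and $\pi_0$ are both normal in $\pi$, the image of
$\pi_1(Z_0)$ in $\pi$ is $\f\cap\pi_0$. Thus $R(\f\cap\pi_0)$ is
finite, and so is $R(\f)$.
\end{proof}

\section{Proof of the main theorem}\label{main proof}

\begin{proof}[Proof of Theorem \ref{main}]
The restriction to $\Gamma$ of the representation of $Aut(\f)$ induced
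by $R$ contains $R$ as a direct summand. We may therefore assume that
$\Gamma=Aut(\f)$.

Let $G=R(\f)$ and let $\A$ be the linear span of $G$ in the algebra of
$m\times m$ matrices. Conjugation by $R(\phi)$ preserves $\A$, so there
is a representation
$$R':Aut(\f)\to GL(\A),\qquad R'(\phi)\big(R(u)\big)=R(\phi(u)).$$
Because $G$ spans $\A$, the group $R'(\f)$ is the quotient of $G$ by
its center.

We check that $R'c:\pi\to GL(\A)$ satisfies the hypotheses of Theorem
\ref{two sides}. By Corollary \ref{finite factors} the proper free
factors $A$ and $A'$ have finite image under $R$, and hence under $R'$.
In particular $R(\delta)$ has some finite order $N$. By (\ref{twist}),
the automorphism $\phi=c(\mu)^N$ conjugates $x_1$ and $x_2$ by
$\delta^{\epsilon N}$ and fixes the other generators. So
$R(\phi(u))=R(u)$ for all $u\in\f$, which says that $R'(\phi)=1$.

Theorem \ref{two sides} shows that $R'(\f)$ is finite. Thus the center
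of $G$ has finite index. The generators $R(x_i)$ of $G$ have finite
order by Corollary \ref{finite factors}, and so $G$ is finite by Lemma
\ref{classical}(4).
\end{proof}

\section{Finite orbits and polynomial growth}\label{applications}

\subsection{Representations with finite orbit}

\begin{proof}[Proof of Corollary \ref{orbits}]
Extend each $\rho\circ\phi$ to the group algebra $K[\f]$, and let $J$
be the intersection of the kernels. Isomorphic representations have the
same kernel, so $J$ has finite codimension. It is invariant under
$Aut(\f)$, which therefore acts on the finite dimensional algebra
$\A=K[\f]/J$ by algebra automorphisms. Let $G$ be the image of $\f$ in
the group of units of $\A$. Since $\rho$ factors through $G$, it
suffices to show that $G$ is finite.

Inner automorphisms act on $\A$ by conjugation. By Theorem \ref{main},
the center of $G$ has some finite index $N$. Let $\ell(u)$ denote left
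multiplication on $\A$ by the image of $u\in\f$. Then $\ell(u)$ and
$\ell(\phi(u))$ are conjugate operators for every $\phi\in Aut(\f)$.
In particular, for $i\ne j$, the operators $\ell(x_ix_j^{Nk})$,
$k\in\mathbb Z$, all have the same eigenvalues.

Let $\beta$ be an eigenvalue of $\ell(x_j^N)$. This operator commutes
with $\ell(x_i)$, so there is an eigenvalue $\alpha$ of $\ell(x_i)$
such that $\alpha\beta^k$ is an eigenvalue of $\ell(x_ix_j^{Nk})$ for
every $k$. The numbers $\alpha\beta^k$ thus lie in a finite set, and
$\beta$ is a root of unity. By Lemma \ref{classical}(1) each $x_j$ has
finite order in $G$, and by Lemma \ref{classical}(4) the group $G$ is
finite.
\end{proof}

\subsection{Polynomially growing subgroups}

Let $T$ be a finite connected graph with edges $E_1,\dots,E_s$, together
with an identification of its fundamental group with $\f$ up to inner
automorphisms. Call a map $h:T\to T$ {\it upper triangular} if it fixes
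the vertices and $h(E_i)=v_iE_iu_i$, where $v_i$ and $u_i$ are closed
paths, possibly trivial, that cross only the edges
$E_1,\dots,E_{i-1}$. We need the Kolchin theorem of Bestvina, Feighn
and Handel.

\begin{thm}[\cite{bfh}]\label{kolchin}
Let $\cal H$ be a finitely generated subgroup of $Out(\f)$ all of whose
elements grow polynomially. There are a graph $T$ as above and a
subgroup of finite index in $\cal H$ each of whose elements is
represented by an upper triangular map of $T$.\qed
\end{thm}

\begin{proof}[Proof of Corollary \ref{polynomial}]
Let $R$ be a representation of $Out(\f)$ in positive characteristic.
Call a subset of $Out(\f)$ {\it small} if its image under $R$ is
finite. Subsets, conjugates and finite products of small sets are
small.

Let $P$ and $\tau_w$ be as in the proof of Proposition \ref{roots}. If
$\phi\in Aut(P)$ is extended to $\f$ by $\phi(x_n)=x_n$, then
$\phi\tau_w\phi^{-1}=\tau_{\phi(w)}$. So the isomorphism class of the
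representation $w\mapsto R(\tau_w)$ of $P$ is fixed by $Aut(P)$. The
rank of $P$ is $n-1\ge 3$, and Corollary \ref{orbits} shows that
$\{\tau_w\mid w\in P\}$ is small. By conjugation the same holds, for
any basis of $\f$ and any element $y$ of that basis, for the set of
automorphisms that multiply $y$ on the right by a word in the other
basis elements. Conjugating by the inversion of $y$ gives the same for
multiplication on the left.

Now let $E$ be an oriented edge of the graph $T$ of Theorem
\ref{kolchin}. Consider the set $M_E$ of outer automorphisms
represented by the maps that send $E$ to $Eu$ and fix the other edges,
where $u$ is a closed path that does not cross $E$. We claim that $M_E$
is small. If $E$ does not separate $T$, then $M_E$ is conjugate to
$\{\tau_w\mid w\in P\}$. If $E$ separates, it determines a splitting
$\f=C'*C$, and the elements of $M_E$ are represented by the
automorphisms that fix $C$ and conjugate $C'$ by an element $u\in C$.
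Choose bases for $C$ and $C'$. Such an automorphism is obtained by
multiplying each basis element of $C'$ in turn, first on the left by
$u^{-1}$ and then on the right by $u$. So $M_E$ is contained in a
finite product of small sets, and the claim follows.

Finally, let $h$ be upper triangular. Let $h_i$ agree with $h$ on $E_i$
and fix the other edges. Then $h=h_s\circ\cdots\circ h_1$, and the
outer class of $h_i$ lies in $M_{E_i}M_{\overline E_i}$, where
$\overline E_i$ is $E_i$ with the opposite orientation. Hence the outer
classes of all upper triangular maps of $T$ form a small set. By
Theorem \ref{kolchin}, $R({\cal H})$ is finite.
\end{proof}

\end{document}
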